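\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{pro}{Properties}
\newtheorem*{fact}{Fact}
\newtheorem{cor}{Corollary}
\newtheorem*{defi}{Definition}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}

\title[Leading terms and H\'enon--Sibony maps]{Leading terms without common zero and the H\'enon--Sibony maps of three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the H\'enon--Sibony maps, or regular polynomial automorphisms, of affine three-space. Up to inversion and affine conjugacy, each is the product of an affine map and an explicit word in generalized H\'enon maps. In particular they are all tame, and their two indeterminacy loci are a point and a line. To our knowledge, such a description was previously available only in the plane (\cite{FM}) and, in dimension three, in degree at most $3$ (\cite{FW,BvS}). In every dimension $n$, the same normal form describes the automorphisms that attain Gabber's bound $\deg F^{-1}\le(\deg F)^{n-1}$. These results are corollaries of an Abhyankar--Moh theorem in several variables: if $m+1$ polynomials generate $K[y_1,\dots,y_m]$ and their leading terms vanish simultaneously only at the origin, then one of these leading terms is a polynomial in the others.
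\end{abstract}

\maketitle

We work over an algebraically closed field $K$ of characteristic $0$. The ring $S=K[y_1,\dots,y_m]$, $m\ge1$, is graded by giving positive integer weights to the variables. We write $\deg p$ for the degree of a polynomial $p$ and $\bar p$ for its leading term, that is, its homogeneous component of highest degree. Let $g_0,\dots,g_m$ be nonconstant polynomials, of degrees $d_0,\dots,d_m$, such that
\begin{equation}\label{hyp}
K[g_0,\dots,g_m]=S\qquad\text{and}\qquad\{\bar g_0=\dots=\bar g_m=0\}=\{0\}\subset K^m .
\end{equation}
By the Nullstellensatz and the graded Nakayama lemma, $S$ is a finite module over $A_0:=K[\bar g_0,\dots,\bar g_m]$. Put $C=K[T_0,\dots,T_m]$ and let $\pi:C\to S$ be the surjection $T_i\mapsto g_i$. Its kernel is a prime ideal of height one, and $X$ denotes a generator of it.

A {\em degree function} on $C$ is a map $w:C\to\N\cup\{-\infty\}$ which takes the value $-\infty$ exactly at $0$ and satisfies $w(ab)=w(a)+w(b)$ and $w(a+b)\le\max\{w(a),w(b)\}$. The associated graded ring $\gr_wC$ is a domain. For $a\ne0$ we write $a^w$ for the class of $a$ in degree $w(a)$. The first example is the weighted degree $w_0$ given by $w_0(T_i)=d_i$.

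\begin{defi}
A degree function $w$ on $C$ is {\em admissible} if
$$\deg\pi(a)\le w(a)\le w_0(a)\qquad\text{for all }a\in C.$$
In that case $\pi_w:\gr_wC\to S$ denotes the graded homomorphism which sends $a^w$ to the component of degree $w(a)$ of $\pi(a)$. We write $A_w$ for its image and $\mathfrak p_w$ for its kernel.
\end{defi}

The function $w_0$ is admissible, and $A_w\supset A_0=A_{w_0}$ for every admissible $w$. The homogeneous prime ideal $\mathfrak p_w$ records the drops of degree: $a^w\in\mathfrak p_w$ if and only if $\deg\pi(a)<w(a)$. The construction in (iii) below is a version of MacLane's augmented valuations (\cite{ML}).

\begin{pro}
Let $w$ be admissible.
\begin{itemize}
\item[(i)] The ideal $\mathfrak p_w$ is the radical of $(X^w)$.
\end{itemize}
Assume moreover that $\mathfrak p_w=(\psi^w)$ for some $\psi\in C$.
\begin{itemize}
\item[(ii)] If $\pi(\psi)=0$, then $A_w=S$.
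\item[(iii)] If $\pi(\psi)$ is nonconstant, with leading term $\xi$, then there are an admissible $w'$ and a graded isomorphism $\gr_{w'}C\simeq A_w[U]$, where $U$ is an indeterminate of degree $\deg\xi$, under which $\pi_{w'}$ becomes the substitution $U\mapsto\xi$.
\end{itemize}
\end{pro}

\begin{proof}
(i) Choose homogeneous generators $s_k$ of the $A_0$-module $S$, finite in number, and preimages $\sigma_k\in C$. Put $c=\max_k(w_0(\sigma_k)-\deg s_k)\ge0$. We claim that
\begin{equation}\label{lift}
\text{every $s\in S$ has a preimage $b\in C$ with $w_0(b)\le\deg s+c$.}
\end{equation}
This is clear for $s=0$. Otherwise write $\bar s=\sum Q_k(\bar g_0,\dots,\bar g_m)s_k$, where $Q_k$ is zero or $w_0$-homogeneous of degree $\deg s-\deg s_k$. Then $b_1=\sum Q_k\sigma_k$ satisfies $w_0(b_1)\le\deg s+c$ and $\deg(s-\pi(b_1))<\deg s$. So (\ref{lift}) follows by induction on $\deg s$.

Let $a^w\in\mathfrak p_w$, so that $\deg\pi(a)\le w(a)-1$. By (\ref{lift}), $\pi(a^{c+1})$ has a preimage $b$ with
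$$w(b)\le w_0(b)\le(c+1)(w(a)-1)+c<w(a^{c+1}).$$
Thus $a^{c+1}-b$ is a multiple of $X$ whose class is $(a^w)^{c+1}$, and $X^w$ divides $(a^w)^{c+1}$. The opposite inclusion holds because $\mathfrak p_w$ is prime and contains $X^w$.

(ii) Given a nonzero $s\in S$, choose a preimage $a$ with $w(a)$ minimal. If $a^w=\psi^wb^w$ for some $b$, then $a-\psi b$ is a preimage of $s$ of smaller degree. Hence $a^w\notin\mathfrak p_w$, and $\bar s=\pi_w(a^w)\in A_w$.

(iii) Put $\gamma=\deg\xi$, so that $0<\gamma<w(\psi)$. Choose elements $b_\lambda\in C$ such that the $\pi_w(b_\lambda^w)$ form a $K$-basis of $A_w=\gr_wC/(\psi^w)$, and let $W$ be their linear span. Since $\gr_wC$ is a domain and $\psi^w$ has positive degree, the products $b_\lambda^w(\psi^w)^j$, $j\ge0$, form a basis of $\gr_wC$. Therefore each $a\in C$ has a unique expansion $a=\sum_jp_j\psi^j$ with $p_j\in W$, and
$$w(a)=\max_j\,\{w(p_j)+jw(\psi)\}.$$
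We define
$$w'(a)=\max_j\,\{w(p_j)+j\gamma\}.$$
Then $\deg\pi(a)\le w'(a)\le w(a)\le w_0(a)$, and $w'(a\psi)=w'(a)+\gamma$.

Expand a product as $b_\lambda b_\mu=\sum_jr_j\psi^j$. The ideal $(\psi^w)$ is prime, so it does not contain $b_\lambda^wb_\mu^w$. It follows that
$$w(r_0)=w(b_\lambda)+w(b_\mu)\qquad\text{and}\qquad\pi_w(r_0^w)=\pi_w(b_\lambda^w)\,\pi_w(b_\mu^w).$$
For $j\ge1$ we have $w(r_j)+j\gamma<w(b_\lambda)+w(b_\mu)$, because $\gamma<w(\psi)$. Consequently $w'$ defines a ring filtration, and the linear bijection
$$\gr_{w'}C\longrightarrow A_w[U],\qquad(b_\lambda\psi^j)^{w'}\longmapsto\pi_w(b_\lambda^w)\,U^j$$
is multiplicative. As $A_w[U]$ is a domain, $w'$ is a degree function. Finally $\pi_{w'}$ sends $(b_\lambda\psi^j)^{w'}$ to $\pi_w(b_\lambda^w)\xi^j$.
\end{proof}

For $m=1$ the second condition in (\ref{hyp}) always holds, and our main result is then the theorem of Abhyankar and Moh (\cite{AM2}, see also \cite{Su}) that one of $d_0,d_1$ divides the other.

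\begin{thm}
Under the assumptions (\ref{hyp}), $S$ is a free $A_0$-module, and one of the leading terms $\bar g_0,\dots,\bar g_m$ is a polynomial in the others.
\end{thm}

\begin{proof}
We shall apply (iii) repeatedly. This requires that $\mathfrak p_w$ stay principal, although the rings $A_w$ are not known to be normal. The next lemma provides this. The extraction of a $q$-th root in its proof is the idea behind the approximate roots of \cite{AM1}.

\begin{lem}
Let $w$ be admissible. Suppose that $\gr_wC=A[U]$, where $A$ is a graded subalgebra of $S$ containing $A_0$, and that $\pi_w$ is a substitution $U\mapsto\xi$. Then $\mathfrak p_w$ is generated by a homogeneous polynomial which is monic in $U$.
\end{lem}

\begin{proof}
The element $\xi$ is integral over $A$, so $\mathfrak p_w$ contains a monic polynomial. By (i), $X^w$ divides a power of it. Hence the leading coefficient of $X^w$ in $U$ is a unit of $A$, that is, a nonzero constant. After rescaling $X$ we may assume that $X^w$ is monic.

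Let $R=U^k+c_1U^{k-1}+\dots+c_k$ be the minimal polynomial of $\xi$ over $\Frac A$. Some multiple $aR$, with $a\in A$ nonzero, lies in $\mathfrak p_w$. By (i) again, $X^w$ divides a power of $aR$. Since $X^w$ is monic and vanishes at $\xi$, we get
$$X^w=R^q\qquad\text{for some }q\ge1 .$$
For $1\le i\le k$, the coefficient of $U^{qk-i}$ in $R^q$ is the sum of $qc_i$ and of a polynomial in $c_1,\dots,c_{i-1}$ with integer coefficients. It belongs to $A$, and $q\ne0$ in $K$. By induction on $i$, all the $c_i$ belong to $A$. Division by $R$ in $A[U]$ now gives $\mathfrak p_w=(R)$, and $R$ is homogeneous because it divides $X^w$.
\end{proof}

We construct admissible degree functions $w_0,w_1,\dots$ such that $\mathfrak p_{w_t}$ is generated by a homogeneous element $R_t$ of degree $\rho_t>0$. We write $A_t=A_{w_t}$. For $t=0$ such a generator exists, because $\gr_{w_0}C=K[T_0,\dots,T_m]$ and $\dim A_0=m$.

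Given $w_t$, choose $\psi\in C$ with $\psi^{w_t}=R_t$. Since $\rho_t>0$, we may subtract a constant from $\psi$ and assume that $\pi(\psi)$ vanishes at the origin. If $\pi(\psi)=0$ we stop. Otherwise (iii) and the Lemma give $w_{t+1}$ and a generator $R_{t+1}\in A_t[U]$, monic of some degree $\ell_{t+1}$ in $U$. Then $A_{t+1}\simeq A_t[U]/(R_{t+1})$ is free of rank $\ell_{t+1}$ over $A_t$, and
$$0<\rho_{t+1}=\ell_{t+1}\deg\pi(\psi)<\ell_{t+1}\rho_t .$$
Suppose that the construction never stops. The $A_t$ form an increasing chain of submodules of the noetherian $A_0$-module $S$, so $\ell_t=1$ for large $t$. The positive integers $\rho_t$ then decrease forever, which is impossible.

So the construction stops at some $t$, and (ii) gives $A_t=S$. Every step of the tower $A_0\subset A_1\subset\dots\subset A_t=S$ is free, hence $S$ is free over $A_0$.

Regularity descends along flat local homomorphisms of noetherian local rings (\cite[Theorem 23.7(i)]{Ma}). Thus $A_0=K[T_0,\dots,T_m]/(R_0)$ is regular at the origin, which means that $R_0$ contains a term $cT_i$ with $c\in K^*$. As $R_0$ is homogeneous and the weights are positive, no other monomial of $R_0$ involves $T_i$. The relation $R_0(\bar g_0,\dots,\bar g_m)=0$ therefore expresses $\bar g_i$ as a polynomial in the other leading terms.
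\end{proof}

The assumption on the characteristic is needed: in characteristic $2$ the polynomials $y^4$ and $y^6+y$ generate $K[y]$.

Two standard remarks will be used freely below. First, $k$ homogeneous polynomials of positive degree whose common zero set has codimension $k$ are algebraically independent. Second, if $\bar p_1,\dots,\bar p_k$ are algebraically independent, then the leading term of $G(p_1,\dots,p_k)$ is $\widetilde G(\bar p_1,\dots,\bar p_k)$, where $\widetilde G$ is the leading term of $G$ for the weights $\deg p_i$.

An automorphism of affine space is {\em elementary} if it adds to one coordinate a polynomial in the others. It is {\em tame} if it is a product of affine and elementary automorphisms, and {\em wild} otherwise. Our first corollary is a case of the Abhyankar--Sathaye embedding conjecture which holds in every dimension. Counterexamples to the unrestricted conjecture have been announced for $m\ge3$ (\cite{OA}).

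\begin{cor}\label{emb}
Let $g:K^m\to K^{m+1}$ be a closed embedding such that the leading terms of its nonconstant components vanish simultaneously only at the origin. Then $\tau\circ g=(0,y_1,\dots,y_m)$ for some tame automorphism $\tau$ of $K^{m+1}$. This applies in particular when $g$ extends to a morphism $\PP^m\to\PP^{m+1}$.
\end{cor}

\begin{proof}
If no component is constant, the Theorem gives an elementary automorphism which lowers the degree of some $g_i$. The hypothesis is preserved, since the other $m$ leading terms already have no common zero except the origin. Repeating this and applying an affine map, we reach the case $g_0=0$.

Now $\bar g_1,\dots,\bar g_m$ are algebraically independent and $K[g_1,\dots,g_m]=S$, whence $K[\bar g_1,\dots,\bar g_m]=S$. Any two minimal systems of homogeneous generators of $S$ have the same degrees, so after reordering $\deg g_i=\deg y_i$. When the variables are grouped by weight, the automorphism $(g_1,\dots,g_m)$ is block triangular with linear diagonal blocks. Hence it is tame. The last assertion is the case of the ordinary degree.
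\end{proof}

From now on $F=(f_1,\dots,f_n)$ is a polynomial automorphism of $K^n$, $n\ge2$, and degrees and leading terms refer to the ordinary grading of $K[x_1,\dots,x_n]$. The relations between the $\bar f_i$ were studied in \cite{Ve,BV}. Those papers also use the fact that a drop of degree forces divisibility by a power of the minimal relation, and combine it with a Jacobian estimate. When the ideal of relations is principal and nonzero, \cite{BV} bounds the weighted degree of its generator by $\sum\deg f_i-n+1$. Under the following hypothesis the generator is in fact linear in one variable.

\begin{cor}\label{aut}
Assume that $Z=\{\bar f_1=\dots=\bar f_n=0\}\subset K^n$ has dimension at most $1$. Then either $F$ is affine, or one of the $\bar f_i$ is a polynomial in the others. In both cases $F$ is tame. In particular, the three leading terms of a wild automorphism of $K^3$ have a nonconstant common factor.
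\end{cor}

\begin{proof}
If the $\bar f_i$ are algebraically independent, they generate $K[x_1,\dots,x_n]$, so they are linear and $F$ is affine. Otherwise their ideal of relations $J$ is a nonzero prime. Since $Z$ is the origin or a finite union of lines, there is a linear hyperplane $\Pi$ with $\Pi\cap Z=\{0\}$ on which no $\bar f_i$ vanishes identically. The restrictions $f_i|_\Pi$ satisfy (\ref{hyp}) with $m=n-1$. The ideal of relations of the $\bar f_i|_\Pi$ is a prime of height one containing $J$, so it equals $J$. By the Theorem, some $\bar f_i$ is a polynomial in the others.

An elementary automorphism then lowers the degree of $f_i$. The other $n-1$ leading terms are unchanged and have zero set $Z$, so the hypothesis persists. Tameness follows by induction on $\sum\deg f_i$.
\end{proof}

The bound on $\dim Z$ cannot be relaxed. Nagata's automorphism of $K^3$ is wild (\cite{SU}), and its leading terms $-x_3(x_1x_3+x_2^2)^2$, $x_3(x_1x_3+x_2^2)$, $x_3$ vanish on a plane.

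We now turn Corollary \ref{aut} into a normal form. Write $x'=(x_1,\dots,x_{n-1})$. For $1\le j\le n-1$ and $P\in K[x']$, consider the generalized H\'enon map
$$h_{j,P}=(x_1,\dots,x_{j-1},\;x_n+P(x'),\;x_{j+1},\dots,x_{n-1},\;x_j).$$

\begin{defi}
A word $H=h_r\circ\dots\circ h_1$, with $r\ge0$ and $h_t=h_{j_t,P_t}$, is {\em reduced of type} $(k_1,\dots,k_r)$ if all $k_t\ge2$ and it passes the following test. Start with the weights $(\omega_1,\dots,\omega_n)=(1,\dots,1)$. For $t=1,\dots,r$ in turn, with $j=j_t$:
\begin{itemize}
\item check that $x_j^{k_t}$ occurs in $P_t$ and that no monomial of $P_t$ has greater weight;
\item check that $k_t\omega_j>\omega_n$;
\item replace $(\omega_j,\omega_n)$ by $(k_t\omega_j,\omega_j)$.
\end{itemize}
A reduced word is {\em balanced of degree} $d$ if $\prod_{t:\,j_t=j}k_t=d$ for each $j=1,\dots,n-1$.
\end{defi}

Let $H$ be reduced. Write $h_t\circ\dots\circ h_1=(u^t,v_t)$, with $u^t=(u^t_1,\dots,u^t_{n-1})$, and put $B_t=K[\bar u^t_1,\dots,\bar u^t_{n-1}]$. Thus $u^0=x'$ and $v_0=x_n$. For $j=j_t$ we have
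\begin{equation}\label{rec}
u^t_j=v_{t-1}+P_t(u^{t-1}),\qquad v_t=u^{t-1}_j,\qquad u^t_i=u^{t-1}_i\quad(i\ne j).
\end{equation}

\begin{fact}
The degrees of $u^t_1,\dots,u^t_{n-1},v_t$ are the weights obtained after step $t$, and the common zero set of the $\bar u^t_i$ is the $x_n$-axis. For $t\ge1$, the ring $B_{t-1}$ is free over $B_t$ with basis $1,\bar v_t,\dots,\bar v_t^{\,k_t-1}$. For every $Q\in K[x']$,
\begin{equation}\label{max}
\deg(v_t+Q(u^t))=\max\{\deg v_t,\deg Q(u^t)\}.
\end{equation}
\end{fact}

\begin{proof}
We argue by induction on $t$. The $\bar u^{t-1}_i$ are algebraically independent, so $P_t(u^{t-1})$ has degree $k_t\omega_j>\omega_n=\deg v_{t-1}$. Hence $\bar u^t_j=\widetilde P_t(\bar u^{t-1})$. Up to a scalar, $\widetilde P_t$ is monic of degree $k_t$ in $x_j$, and this gives the assertions on degrees, zeros and bases. Finally $\bar v_t\notin B_t$: this is clear for $t=0$, and follows from $k_t\ge2$ for $t\ge1$. So no cancellation can occur in (\ref{max}).
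\end{proof}

Let $F$ have degree $d=\max\deg f_i\ge2$. The indeterminacy locus $I(F)$ of its extension to $\PP^n$ is the common zero set, in the hyperplane at infinity, of the homogeneous components of degree $d$ of the $f_i$. Let $p_\infty$ be the point at infinity of the $x_n$-axis, and let $L_\infty$ be the part at infinity of the hyperplane $x_n=0$. Gabber's bound (\cite{BCW}) states that $\deg F^{-1}\le d^{n-1}$, and the next corollary determines the case of equality. For $n=2$ condition (a) always holds, and one recovers Jung's theorem (\cite{Ju}) together with the polydegree of \cite{FM}.

\begin{cor}\label{nf}
For an automorphism $F$ of $K^n$ of degree $d\ge2$, the following are equivalent:
\begin{itemize}
\item[(a)] $I(F)$ is finite;
\item[(b)] $\deg F^{-1}=d^{n-1}$;
\item[(c)] $F=\alpha\circ H\circ\beta$, where $\alpha,\beta$ are affine and $H$ is a reduced word, balanced of degree $d$.
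\end{itemize}
In this case $I(F)=\{\beta^{-1}(p_\infty)\}$ and $I(F^{-1})=\alpha(L_\infty)$, and the type of $H$ depends only on $F$.
\end{cor}

\begin{proof}
(b)$\Rightarrow$(a). Let the $i$-th component of $F^{-1}$ have degree $N=d^{n-1}$. Choose a line $\{\lambda_1=\dots=\lambda_{n-1}=0\}$, with the $\lambda_k$ affine, on which this component still has degree $N$. For a general $c\in K$, the system
$$x_i=c,\qquad\lambda_1\circ F=\dots=\lambda_{n-1}\circ F=0$$
has exactly $N$ solutions in $K^n$. Homogenize its equations in degrees $1,d,\dots,d$. The number of irreducible components of an intersection of projective hypersurfaces is at most the product of their degrees (\cite[Example 12.3.1]{Fu}), so there is no solution at infinity. The last $n-1$ equations hold on $I(F)$. Hence $I(F)$ is disjoint from a hyperplane of $\PP^n$, and is finite.

(a)$\Rightarrow$(c). We first prove the following claim by induction on $\sum\deg f_i$:

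{\em if $F$ is any automorphism with $\dim\{\bar f_1=\dots=\bar f_{n-1}=0\}=1$, then $F=\varepsilon\circ H\circ\beta$, where $\beta$ is affine, $H$ is reduced and $\varepsilon=(x',x_n+Q(x'))$ for some polynomial $Q$.}

If $F$ is affine, take the empty word. If $\bar f_n\in K[\bar f_1,\dots,\bar f_{n-1}]$, a map of the form $\varepsilon$ lowers the degree of $f_n$, and the induction hypothesis applies. In the remaining case, Corollary \ref{aut} gives an index $j<n$ and a relation
$$\bar f_j=P_0(\bar u),\qquad\text{where }u=(f_1,\dots,f_{j-1},f_n,f_{j+1},\dots,f_{n-1})$$
and $P_0$ is homogeneous for the weights $\deg u_i$. The polynomial $P_0$ contains a pure power $x_j^k$. Indeed, otherwise $\bar f_j$ would vanish on the common zero set of the $n-2$ forms $\bar f_i$, $i\ne j,n$, which has dimension at least $2$. Moreover $k\ge2$, because $\bar f_n\notin K[\bar f_1,\dots,\bar f_{n-1}]$.

Put $v=f_j-P_0(u)$, so that $\deg v<\deg f_j$. The $n-1$ forms $\bar u_i$ have the same common zeros as $\bar f_1,\dots,\bar f_n$, and this zero set has dimension $1$. So the induction hypothesis applies to the automorphism $(u,v)$. It gives
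$$v=v'+Q(u),\qquad(u,v')=H'\circ\beta,$$
with $H'$ reduced and $\beta$ affine. By the Fact, the final weights of $H'$ are the degrees of $u_1,\dots,u_{n-1},v'$. By (\ref{max}), both $v'$ and $Q(u)$ have degree less than $\deg f_j=k\deg u_j$. Hence the word $H=h_{j,P_0+Q}\circ H'$ is reduced, and $F=H\circ\beta$. This proves the claim.

Now assume (a). The homogeneous components of degree $d$ of the $f_i$ span a linear system on $\PP^{n-1}$ with finite base locus, so $n-1$ general members of it have finite intersection. After a general linear change in the target, $f_1,\dots,f_{n-1}$ therefore have degree $d$ and satisfy the hypothesis of the claim. In the resulting decomposition $\varepsilon\circ H\circ\beta$, the word $H$ is balanced of degree $d$ by the Fact. By (\ref{max}) we have $d\cdot\deg Q\le\deg f_n\le d$, so $\varepsilon$ is affine.

(c)$\Rightarrow$(a),(b). For the rest of the proof we may assume $F=H$. The $u^r_i$ have degree $d$ and $\deg v_r=d/k_r<d$, so the Fact gives $I(F)=\{p_\infty\}$.

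Let $\delta(G)$ be the total degree of $G\in K[x_1,\dots,x_n]$ when it is written as a polynomial in $f_1,\dots,f_n$. Put $e_t=k_{t+1}\cdots k_r$, so that $e_r=1$ and $e_0=d^{n-1}$, and put $\theta_t=e_t/\deg v_t$. We show by descending induction on $t$ that, for some $c_t\in K^*$,
\begin{equation}\label{inv}
\delta(v_t-c_tf_n^{e_t})<e_t\qquad\text{and}\qquad\delta(u^t_i)<\theta_t\deg u^t_i\quad(1\le i\le n-1).
\end{equation}
For $t=r$ this holds because $(u^r,v_r)=F$ and $\deg v_r<d$. Assume it for some $t\ge1$, and let $j=j_t$. By (\ref{rec}),
$$v_{t-1}=u^t_j-P_t(u^{t-1}),$$
where $u^{t-1}$ consists of $v_t$ and of the $u^t_i$, $i\ne j$. The degree of $u^t_j$ and the weights of the monomials of $P_t$ are at most $k_t\deg v_t$. By (\ref{inv}), every term on the right, except the one in $v_t^{k_t}$, therefore satisfies
$$\delta<\theta_tk_t\deg v_t=e_{t-1}.$$
This gives the first assertion for $t-1$. Since $\deg v_{t-1}<k_t\deg v_t$, we have $\theta_{t-1}>\theta_t$, which gives the second.

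For $t=0$, (\ref{inv}) says that the last component of $F^{-1}$ has leading term $c_0x_n^{e_0}$ and that the other components have smaller degree. Thus $\deg F^{-1}=d^{n-1}$ and $I(F^{-1})=L_\infty$.

It remains to recover the type from $F$. For $a\ge1$, let $E_a$ be the algebra generated by the leading terms of the nonzero polynomials $G$ with $\delta(G)\le a$. For $a\ge e_0$ it is $K[x_1,\dots,x_n]$. We claim that
$$E_a=B_{t-1}\qquad\text{for }e_t\le a<e_{t-1},\quad1\le t\le r .$$
The algebra $B_{t-1}$ is generated by $\bar f_1,\dots,\bar f_{n-1},\bar v_t,\dots,\bar v_r$, so it lies in $E_a$. Conversely, by (\ref{inv}) each $v_s$ is, up to a scalar, monic of degree $e_s$ in $f_n$. The products
$$v_t^{a_t}\cdots v_r^{a_r},\qquad0\le a_s<k_s,$$
thus form a basis of the $K[f_1,\dots,f_{n-1}]$-module of polynomials of degree less than $e_{t-1}$ in $f_n$. By the Fact, their leading terms form a basis of $B_{t-1}$ over $B_r=K[\bar f_1,\dots,\bar f_{n-1}]$. So no cancellation of leading terms occurs when a polynomial $G$ with $\delta(G)<e_{t-1}$ is expanded in these products, and $\bar G\in B_{t-1}$.

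It follows that $e_0,\dots,e_{r-1}$ are exactly the integers $a\ge2$ with $E_a\ne E_{a-1}$. This set is unchanged when $F$ is composed with affine maps, and it determines $(k_1,\dots,k_r)$.
\end{proof}

Following Sibony (\cite{Si}), an automorphism $F$ of degree at least $2$ is called {\em regular}, or a {\em H\'enon--Sibony map}, if $I(F)\cap I(F^{-1})=\emptyset$. In the plane these maps are affinely conjugate to products of generalized H\'enon maps (\cite{FM}). The lack of a classification in higher dimension is pointed out, for instance, in \cite{Vi}. For $n=3$, the cases of degree $2$ and $3$ are covered by the lists of \cite{FW} and \cite{BvS}. We can now treat all degrees. For $n\ge4$ we obtain the maps for which one of the two loci is finite; we make no claim when both have positive dimension.

\begin{cor}[Classification of H\'enon--Sibony maps in dimension three]
An automorphism $F$ of $K^3$ is a H\'enon--Sibony map if and only if $F$ or $F^{-1}$ is conjugate, by an affine map, to
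$$\alpha\circ h_r\circ\dots\circ h_1,$$
where
\begin{itemize}
\item each $h_t$ is $(x_3+P_t(x_1,x_2),\,x_2,\,x_1)$ or $(x_1,\,x_3+P_t(x_1,x_2),\,x_2)$;
\item the word $h_r\circ\dots\circ h_1$ is reduced and balanced of some degree $d\ge2$;
\item $\alpha$ is an affine automorphism whose linear part has invertible upper left $2\times2$ block.
\end{itemize}
In particular $F$ is tame, one of $I(F)$, $I(F^{-1})$ is a point, and the other is a line.

For every $n\ge2$, the same description, with the maps $h_{j,P}$ and the upper left block of size $n-1$, gives all H\'enon--Sibony maps of $K^n$ for which $I(F)$ or $I(F^{-1})$ is finite.
\end{cor}

\begin{proof}
Two curves in the projective plane always meet. So if $n=3$ and $F$ is a H\'enon--Sibony map, one of $I(F)$, $I(F^{-1})$ is finite, and it suffices to prove the last assertion. Replacing $F$ by $F^{-1}$ if necessary, we consider the automorphisms of degree at least $2$ with $I(F)$ finite.

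By Corollary \ref{nf}, these are exactly the affine conjugates of the maps $\alpha\circ H$, with $\alpha$ affine and $H$ reduced and balanced of degree at least $2$. The two indeterminacy loci of $\alpha\circ H$ are $\{p_\infty\}$ and $\alpha(L_\infty)$. They meet if and only if the linear part of $\alpha$ sends a nonzero vector of the hyperplane $x_n=0$ into the $x_n$-axis, that is, if and only if its upper left block of size $n-1$ is singular.
\end{proof}

\end{document}
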